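\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\newcommand{\gc}{\gtrsim}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\meas}{meas}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Weak type bounds for rough operators with variable kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weak type $(1,1)$ inequalities are proved for maximal functions and
maximal singular integrals whose rough homogeneous kernel varies
measurably with the point of integration. For the maximal function in
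the plane the optimal Orlicz condition on the kernel is
$L(\log L)^{1/2}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a measurable function on $\R^d\times S^{d-1}$, $d\ge2$,
and write $z'=z/|z|$. We consider the maximal function
\[
M_\Omega f(x)=\sup_{r>0}r^{-d}\int_{|x-y|<r}|\Omega(y,(x-y)')f(y)|\,dy
\]
and, under the condition
\begin{equation}\label{canc}
\int_{S^{d-1}}\Omega(y,\theta)\,d\theta=0,\qquad y\in\R^d,
\end{equation}
the singular integrals
\[
T_{\Omega,r}f(x)=\int_{|x-y|>r}\frac{\Omega(y,(x-y)')}{|x-y|^d}f(y)\,dy,
\qquad T_\Omega^*f=\sup_{r>0}|T_{\Omega,r}f| .
\]
No regularity is assumed in either variable. These integrals are the
transposes of the {\it variable kernel} operators of Calder\'on and
Zygmund \cite{cz56}, \cite{cz78}, in which $\Omega(x,\cdot)$ appears
in place of $\Omega(y,\cdot)$. For bounded $\Omega$ both kinds of
operators are bounded on $L^p$, $1<p<\infty$; for unbounded $\Omega$
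see also \cite{cdr}.

At $p=1$ the operators with kernel $\Omega(x,\cdot)$ need not be of
weak type, even if $|\Omega|\le1$. To see this, let $f$ put mass
$N^{-d}$ on a tiny ball about each point of $N^{-1}\Z^d\cap[0,1)^d$.
For most $x$ in the unit cube there is an odd $\Omega(x,\cdot)$ which
equals $1$ at $(x-y)'$ for all $y$ in the support of $f$, and the
integral is then $\gc\log N$. For the kernels $\Omega(y,\cdot)$ the
weak type $(1,1)$ problem has, to our knowledge, remained open, also
for bounded $\Omega$. We show that it has a positive answer.

Let $\Phi_\alpha(t)=t\log^\alpha(e+t)$, and let $\|\Omega\|_{(\alpha)}$
be the infimum of all $A>0$ such that
$\int\Phi_\alpha(|\Omega(y,\theta)|/A)\,d\theta\le1$ for almost every
$y$. This is finite if $\Omega(y,\cdot)$ is bounded in $L^q(S^{d-1})$
for some $q>1$. By $\Omega_o$ and $\Omega_e$ we denote the odd and even
parts of $\Omega$ with respect to $\theta$.

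\begin{theorem}\label{mainthm}
Let $d\ge2$ and $f\in L^1(\R^d)$. Then
\[
\|M_\Omega f\|_{L^{1,\infty}}\le C_d\|\Omega\|_{(1)}\|f\|_1 .
\]
If \eqref{canc} holds, then also
\[
\|T^*_\Omega f\|_{L^{1,\infty}}\le
C_d\big(\|\Omega_o\|_{(1)}+\|\Omega_e\|_{(2)}\big)\|f\|_1 ,
\]
and, when the right side is finite, $\lim_{r\to0}T_{\Omega,r}f$ exists
almost everywhere.
\end{theorem}

For the maximal function in the plane we can identify the exact
condition.

\begin{theorem}\label{planethm}
Let $d=2$. Then
\[
\|M_\Omega f\|_{L^{1,\infty}}\le C\|\Omega\|_{(1/2)}\|f\|_1 .
\]
If $Y$ is a Young function with
$\liminf_{t\to\infty}Y(t)/\Phi_{1/2}(t)=0$, then there is an $\Omega$
with $\sup_y\|\Omega(y,\cdot)\|_{L^Y(S^1)}<\infty$ for which $M_\Omega$
is not of weak type $(1,1)$.
\end{theorem}

When $\Omega$ does not depend on $y$ there is an extensive theory.
After the two-dimensional work of Christ \cite{ch} and Hofmann
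\cite{ho}, the weak type bound for $\Omega\in L\log L$ was obtained by
Christ and Rubio de Francia \cite{cr} for $M_\Omega$, by Seeger
\cite{se96} for the principal value in all dimensions, and by Lai
\cite{lai} for $T^*_\Omega$. Refinements can be found in \cite{bs},
\cite{cj}. It was shown in \cite{ans} that $\Omega\in L^1$ is not
enough for $M_\Omega$, and that $L(\log L)^{1/2}$ suffices in the
plane. The positive part of Theorem \ref{planethm} extends the latter
result. The weak type theorems for operators that are not convolutions
in \cite{dl}, \cite{lx} concern a fixed rough function $\Omega(x-y)$
multiplied by a regular kernel, and the one in \cite{se14} concerns a
regular kernel multiplied by line averages of a bounded function. They
do not allow the angular part to change arbitrarily from one point $y$
to the next. We point out that our hypothesis on $\Omega_e$ is one
logarithm stronger than what is needed for convolutions.

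We regard $f(y)\Omega(y,\theta)$ as a density on the space of rays,
and subtract averages over the Calder\'on--Zygmund cubes separately
for each direction. The resulting bad functions are handled by the
microlocal splitting of \cite{se96}, \cite{se14}. The good function
is now unbounded and needs its own argument. In two dimensions we use
a stopping time in the space of rays, in the spirit of \cite{ch}.
Carleson's embedding theorem then bounds a square function by the
dissipation of $\int\Phi_{1/2}(\Omega)$ under the heat flow in the
angular variable. The counterexample superposes Besicovitch sets at
widely separated scales.

\smallskip
\noindent{\it Notation.} Constants $C$, $c$, and those implied by
$\lc$, depend only on $d$. If $H$ is a function of $(y,\theta)$ then
$H_\theta=H(\cdot,\theta)$. Convolution operators on $\R^d$, and the
Fourier transform $\widehat g(\xi)=\int g(y)e^{-i\inn y\xi}dy$, act
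in the variable $y$.

\smallskip
\noindent{\it This paper.} The theorems are reduced in
\S\ref{decomp} to four propositions, whose proofs occupy
\S\S\ref{goodsec}--\ref{lowersec}. Some questions are collected in
\S\ref{open}.

\section{Decompositions and main estimates}\label{decomp}

Fix a nonnegative $\beta\in C_0^\infty((1/2,2))$ with
$\sum_j\beta(2^{-j}t)=1$ for $t>0$. For $H\in L^1(\R^d\times S^{d-1})$
put
\begin{align*}
A_{j,\theta}g(x)&=\int g(x-t\theta)\beta(2^{-j}t)\frac{dt}t,\\
T_jH(x)&=\int A_{j,\theta}H_\theta(x)\,d\theta
=\int H(y,(x-y)')\frac{\beta(2^{-j}|x-y|)}{|x-y|^d}\,dy .
\end{align*}
The multiplier of $A_{j,\theta}$ is $m(2^j\inn\theta\xi)$, with $m$ a
Schwartz function, and $\|T_jH\|_1\lc\|H\|_1$. Integrating against
$(1+|x|)^{-2}$ one sees that $\sum_{j\ge l}T_j|H|$ is finite almost
everywhere; this justifies the rearrangements of series below. Set
\[
T^\sharp H=\sup_l\Big|\sum_{j\ge l}T_jH\Big| .
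\]
With $F(y,\theta)=f(y)\Omega(y,\theta)$ we have
\begin{equation}\label{reduction}
M_\Omega f\lc\sup_jT_j|F|,\qquad
T_\Omega^*f\le T^\sharp F+C\sup_jT_j|F| .
\end{equation}

We absorb the argument of $f$ into $\Omega$, so that $f\ge0$. We also
assume
\begin{equation}\label{norm}
\int\Phi_\alpha(|\Omega(y,\theta)|)\,d\theta\le1,\qquad y\in\R^d,
\end{equation}
with the appropriate $\alpha\in\{1/2,1,2\}$; note that $\Phi_\alpha$
is convex. By homogeneity it is enough to show that the maximal
functions in \eqref{reduction} exceed some constant $C$ only on a set
of measure $O(\|f\|_1)$.

Let $\fQ$ be the family of maximal dyadic cubes on which the average
of $f$ exceeds $1$. The side length of $Q\in\fQ$ is denoted by
$2^{L(Q)}$. Then $\sum|Q|\le\|f\|_1$ and $\int_Qf\le2^d|Q|$. Let
\[
\mathbb E_QH(y,\theta)=\mathbf 1_Q(y)\frac1{|Q|}\int_QH(z,\theta)\,dz .
\]
Define $g=f$ and $G=F$ outside $\bigcup Q$, and $g=\mathbb E_Qf$ and
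$G=\mathbb E_QF$ on $Q$. Then $g\le2^d$, $\|g\|_1=\|f\|_1$, and
$G=g\widetilde\Omega$, where $\widetilde\Omega$ satisfies \eqref{norm}
by Jensen's inequality. Hence
\begin{equation}\label{Gbound}
\iint\Phi_\alpha(|G|)\,d\theta\,dy\lc\|f\|_1 .
\end{equation}
Oddness and the property \eqref{canc} pass from $\Omega$ to $G$. We
shall apply the following estimate to $G$.

\begin{proposition}\label{goodprop}
Let $H\in L^1(\R^d\times S^{d-1})$.

(i) $\meas\{\sup_jT_j|H|>C\}\lc\iint\Phi_1(|H|)$.

(ii) If $H$ is odd in $\theta$, then
$\meas\{T^\sharp H>C\}\lc\iint\Phi_1(|H|)$.

(iii) If $\int H_\theta\,d\theta=0$, then
$\meas\{T^\sharp H>C\}\lc\iint\Phi_2(|H|)$.
\end{proposition}

Next let
\[
\gamma=\frac1{2d+4},\qquad\eps=\frac\gamma4 .
\]
For $Q\in\fQ$ and $s\ge1$ we split $F\mathbf 1_Q=F_Q^s+R_Q^s$, where
$F_Q^s$ is the part with $|\Omega|\le2^{\eps s}$, and we put
$b_Q^s=F_Q^s-\mathbb E_QF_Q^s$. With $h_Q=(f+g)\mathbf 1_Q$,
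\begin{equation}\label{bprops}
\int b_Q^s(y,\theta)\,dy=0,\qquad
|b_Q^s(y,\theta)|\le2^{\eps s}h_Q(y),\qquad
\|b_Q^s\|_1+\|h_Q\|_1\lc|Q| .
\end{equation}
If $j\le L(Q)$ then $T_j((F-G)\mathbf 1_Q)$ is supported in the
concentric dilate $5Q$. Thus, outside the set $\bigcup5Q$ of measure
$O(\|f\|_1)$,
\begin{equation}\label{split}
T_jF=T_jG+\sum_{s\ge1}\sum_{L(Q)=j-s}
\big(T_jb_Q^s+T_jR_Q^s-T_j\mathbb E_QR_Q^s\big).
\end{equation}

\begin{proposition}\label{badprop}
Let
$B_s=\sup_l\big|\sum_{j\ge l}\sum_{L(Q)=j-s}T_jb_Q^s\big|$. Then
\[
\meas\Big\{\sum_{s\ge1}B_s>C\Big\}\lc\|f\|_1 .
\]
\end{proposition}

Observe that $|\sum_{L(Q)=j-s}T_jb^s_Q|\le2B_s$ for each single $j$.

\subsection*{Proof of Theorem \ref{mainthm}}
For $\alpha\ge1$ the terms in \eqref{split} which contain $R_Q^s$ are
summable in $L^1$, over all $j$, $s$ and $Q$, because
\[
\sum_s\sum_Q\|R_Q^s\|_1\le
\iint|F|\;\#\{s\ge1:2^{\eps s}<|\Omega|\}\,d\theta\,dy\lc\|f\|_1 .
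\]
Apply \eqref{split} with $|\Omega|$ in place of $\Omega$. Then
\eqref{Gbound} and Propositions \ref{goodprop}(i) and \ref{badprop}
give the weak type bound for $\sup_jT_j|F|$, and so for $M_\Omega$.
In the same way we bound $T^\sharp(f\Omega_o)$, using part (ii) and
$\alpha=1$, and $T^\sharp(f\Omega_e)$, using part (iii) and
$\alpha=2$. By \eqref{reduction} the bound for $T^*_\Omega$ follows.

Let $X$ be the separable Banach space of functions of mean zero on
$S^{d-1}$ with odd part in $L\log L$ and even part in $L(\log L)^2$.
Every $F\in L^1(\R^d;X)$ can be written as $f\Omega$ with
$f(y)=\|F(y,\cdot)\|_X$. We have therefore proved a maximal inequality
on $L^1(\R^d;X)$. The principal value exists for finite sums
$\sum f_k(y)\Omega_k(\theta)$ with $f_k\in C_0^\infty$ and
$\Omega_k\in X$. These are dense, so it exists almost everywhere for
all $F$. \qed

\subsection*{The planar case}
Here the $L^1$ estimate for the remainders, and Proposition
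\ref{goodprop}, are replaced by the following.

\begin{proposition}\label{planeprop}
Let $d=2$ and $\alpha=1/2$. Suppose that $f$ and $\Omega$ are bounded
and nonnegative, and that $f$ has compact support. Then
\[
\meas\Big\{\sup_jT_jG+\sup_j\sum_{s\ge1}\sum_{L(Q)=j-s}T_jR_Q^s>C\Big\}
\lc\|f\|_1 .
\]
\end{proposition}

\begin{proposition}\label{lowerprop}
For every integer $k\ge1$ there is a function $\Omega^k$ on
$[0,1]^2\times S^1$ such that each $\Omega^k(y,\cdot)$ is $2^{k^2}$
times the indicator of an arc of length at most $2^{-k^2}$, and
\[
\meas\{M_{\Omega^k}\mathbf 1_{[0,1]^2}>ck\}\ge c .
\]
\end{proposition}

\subsection*{Proof of Theorem \ref{planethm}}
For the upper bound, monotone convergence allows us to make the
assumptions of Proposition \ref{planeprop}. The terms
$-T_j\mathbb E_QR^s_Q$ in \eqref{split} are then nonpositive and can be
dropped. Propositions \ref{badprop} and \ref{planeprop} take care of
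the others.

Conversely, suppose that $M_\Omega$ is of weak type whenever
$\Omega(y,\cdot)$ is bounded in $L^Y$. Let $t_k=Y^{-1}(2^{k^2})$, so
that $\|\Omega^k(y,\cdot)\|_{L^Y}\le Y(t_k)/t_k$. Placing translates
of the functions $t_k\Omega^k/Y(t_k)$ on disjoint unit squares, we
obtain from Proposition \ref{lowerprop} that $Y(t_k)/t_k\ge c_Yk$ with
$c_Y>0$. In particular $t_k\le2^{k^2}/c_Y$. Since $Y(t)/t$ is
nondecreasing, $\liminf Y(t)/\Phi_{1/2}(t)>0$. \qed

\section{Proof of Proposition \ref{goodprop}}\label{goodsec}

Let $U$ be a sublinear operator whose weak $(1,1)$ and $L^2$ norms are
$O(N)$. Splitting $u$ at height $t/N$ we get
\[
\meas\{|Uu|>t\}\lc\frac Nt\int_{N|u|>t}|u|
+\frac{N^2}{t^2}\int_{N|u|\le t}|u|^2 ,
\]
and integration over $t>\mu$ yields
\begin{equation}\label{zyg}
\int(|Uu|-\mu)_+\,dx\lc N\int|u|\log(e+N|u|/\mu)\,dx .
\end{equation}

In (i) and (ii) the function to be estimated is at most
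$C\int U_\theta H_\theta\,d\theta$. Here $U_\theta$ is the
Hardy--Littlewood maximal operator, respectively the maximal Hilbert
transform, in the direction $\theta$. This integral is
$\le C+C\int(U_\theta H_\theta-1)_+\,d\theta$, so \eqref{zyg} and
Chebyshev's inequality prove (i) and (ii).

For (iii) we use a frequency decomposition as in \cite{dr}. Let $P_j$
have the multiplier $\varphi(2^j\xi)$, where $\varphi$ is smooth,
equals $1$ for $|\xi|\le1$ and vanishes for $|\xi|\ge2$. Let
$\Delta_j=P_j-P_{j+1}$. For every $k$,
\begin{equation}\label{lac}
\Big\|\sup_l\Big|\sum_{j\ge l}\Delta_{j-k}u_j\Big|\Big\|_2^2
\lc\sum_j\|\Delta_{j-k}u_j\|_2^2 .
\end{equation}
Indeed, if $j$ is restricted to a residue class modulo $3$, each
partial sum arises from the full sum by applying some $P_i$, and the
Hardy--Littlewood theorem applies.

For $N\ge1$ let $\kappa_{j,\theta}^N$ be the convolution kernel of
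\[
A_{j,\theta}P_{j-N}-m(0)P_j
=(A_{j,\theta}-m(0))P_j+\sum_{k=1}^NA_{j,\theta}\Delta_{j-k},
\]
and let $U_\theta^Nu=\sup_l|\sum_{j\ge l}\kappa^N_{j,\theta}*u|$. The
kernels of $(A_{j,\theta}-m(0))P_j$ are the dyadic dilates of a
Schwartz function of mean zero, with bounds uniform in $\theta$. They
contribute a standard maximal singular integral. Together with
\eqref{lac} this shows $\|U^N_\theta\|_{L^2\to L^2}\lc N$. Moreover
\[
\|\nabla\kappa_{j,\theta}^N\|_1\lc2^{N-j},\qquad
\int_{|x|>R}|\kappa^N_{j,\theta}|\lc\min\{1,2^j/R\},
\]
whence
$\sum_j\int_{|x|>2|y|}|\kappa^N_{j,\theta}(x-y)-\kappa^N_{j,\theta}(x)|\,dx\lc N$.
By the Calder\'on--Zygmund argument the weak $(1,1)$ norm of
$U_\theta^N$ is $O(N)$ as well.

Write $H=\sum_{n\ge1}H^n$, where $H^1$ is the part with $|H|\le2$ and
$H^n$, $n\ge2$, is the part with $2^{n-1}<|H|\le2^n$. Since
$\int P_jH_\theta\,d\theta=0$,
\[
T^\sharp H\le\sum_n\int U_\theta^{2n}H^n_\theta\,d\theta
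+\sum_n\sum_{k>2n}\sup_l\Big|\sum_{j\ge l}\Delta_{j-k}T_jH^n\Big|
=:I+II .
\]
Now $I\le C+\sum_n\int(U^{2n}_\theta H^n_\theta-n^{-2})_+\,d\theta$.
By \eqref{zyg} the last sum has $L^1$ norm
$\lc\sum_nn^2\|H^n\|_1\lc\iint\Phi_2(|H|)$.

For $|\xi|\approx2^{k-j}$ we have
$\int|m(2^j\inn\theta\xi)|^2d\theta\lc2^{-k}$. By Plancherel's theorem
and the Cauchy--Schwarz inequality in $\theta$,
\[
\|\Delta_{j-k}T_jH^n\|_2^2\lc2^{-k}\|\Delta_{j-k}H^n\|_2^2 .
\]
Thus \eqref{lac} gives
$\|II\|_2\lc\sum_n2^{-n}\|H^n\|_2\lc\|H\|_1^{1/2}$, and Chebyshev's
inequality finishes the proof. \qed

\section{Proof of Proposition \ref{badprop}}\label{badsec}

By Fatou's lemma it suffices to prove the estimate, uniformly, for
finite subfamilies of $\fQ$. Fix $s\ge1$ and write $j(Q)=L(Q)+s$. The
first step follows \cite{se96} and \cite[\S5]{se14}. What matters for
us is that the $L^1$ part can be carried out for one direction at a
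time, while the $L^2$ part uses only a majorant of $b_Q^s$.

\begin{lemma}\label{microlocal}
There is a splitting $T_{j(Q)}b_Q^s=U_Q+V_Q$ such that
$\|U_Q\|_1\lc2^{-s/2}|Q|$ and, for every $\cA\subset\fQ$,
\[
\Big\|\sum_{Q\in\cA}V_Q\Big\|_2^2\lc2^{-\gamma s/2}\sum_{Q\in\cA}|Q| .
\]
\end{lemma}

\begin{proof}
Let $\rho=2^{-\gamma s}$. Let $\nu$ run through a maximal
$\rho$-separated subset of $S^{d-1}$, and partition the sphere into
measurable sets $\Theta_\nu\subset\{|\theta-\nu|\le\rho\}$. Choose
$\phi\in C^\infty_0((-3,3))$ equal to $1$ on $[-2,2]$, and let
$\Pi_\nu$ have the multiplier $\phi(\rho^{-1}\inn\nu{\xi'})$. With
$j=j(Q)$ put
\begin{gather*}
X_Q^\nu=\int_{\Theta_\nu}A_{j,\theta}[b^s_Q(\cdot,\theta)]\,d\theta,\\
U_Q=\sum_\nu(I-\Pi_\nu)X_Q^\nu,\qquad V_Q=\sum_\nu\Pi_\nu X_Q^\nu .
\end{gather*}

Let $\theta\in\Theta_\nu$ and let $\kappa_l$ be the kernel of
$\Delta_{-l}(I-\Pi_\nu)A_{j,\theta}$. On the support of
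$\widehat\kappa_l$ we have $|\xi|\approx2^l$ and
$|\inn\theta\xi|\ge\rho|\xi|$. So the derivatives of
$\widehat\kappa_l(2^l\cdot)$ of order at most $d+1$ are
\[
\lc(\rho^{-1}+2^{j+l})^{d+1}(1+\rho2^{j+l})^{-d-3}
=\rho^{-d-1}(1+\rho2^{j+l})^{-2}.
\]
The same bound then holds for $2^{-l}\|\nabla\kappa_l\|_1$. The
function $b_Q^s(\cdot,\theta)$ has integral zero and lives on a cube
of side $2^{j-s}$. Hence
\begin{align*}
\sum_{l\in\Z}\|\kappa_l*b_Q^s(\cdot,\theta)\|_1
&\lc\rho^{-d-1}\sum_l\frac{2^{j+l-s}}{(1+\rho2^{j+l})^2}
\,\|b_Q^s(\cdot,\theta)\|_1\\
&\lc\rho^{-d-2}2^{-s}\|b_Q^s(\cdot,\theta)\|_1 .
\end{align*}
As $\rho^{-d-2}=2^{s/2}$, integration in $\theta$ gives the bound for
$U_Q$.

Let $\tau_j^\nu$ be the tube centered at the origin with axis $\nu$,
length $2^{j+2}$ and radius $2^{j+1}\rho$, and let
$\sigma^\nu_j=2^{-jd}\mathbf 1_{\tau_j^\nu}$. By \eqref{bprops},
$|X_Q^\nu|\lc2^{\eps s}\sigma^\nu_{j(Q)}*h_Q$. For $i\le j$ we have
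$\sigma_j^\nu*\sigma_i^\nu\lc\rho^{d-1}2^{-jd}\mathbf 1_{2\tau_j^\nu}$.
The cubes $Q'$ with $j(Q')\le j$ have side length at most $\rho2^j$.
Those which meet a given translate of $2\tau^\nu_j$ therefore have
total volume $O(\rho^{d-1}2^{jd})$, and so
\[
\sum_{j(Q')\le j}\sigma_j^\nu*\sigma^\nu_{j(Q')}*h_{Q'}\lc\rho^{2d-2}
\]
everywhere. Expanding the square we obtain
\[
\Big\|\sum_{Q\in\cA}X_Q^\nu\Big\|_2^2
\lc2^{2\eps s}\rho^{2d-2}\sum_{Q\in\cA}|Q| .
\]
There are $O(\rho^{1-d})$ vectors $\nu$, and each $\xi\ne0$ lies in the
support of $O(\rho^{2-d})$ of the multipliers of the $\Pi_\nu$. By
Plancherel's theorem and the Cauchy--Schwarz inequality,
$\|\sum_\cA V_Q\|_2^2\lc2^{2\eps s}\rho\sum_\cA|Q|$, as asserted.
\end{proof}

To include the supremum in $l$ we use the Rademacher--Menshov
argument. It has been applied to rough maximal truncations in
\cite{lai}, \cite{bs}.

The function $T_{j(Q)}b_Q^s$ is supported in a cube of side
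$5\cdot2^{j(Q)}$. This cube lies in a cube $J(Q)$ of side $2^{j(Q)+4}$
belonging to one of the $3^d$ nested grids
\[
\{2^n([0,1)^d+k+(-1)^na):n\in\Z,\ k\in\Z^d\},\qquad
a\in\{0,\tfrac13,\tfrac23\}^d .
\]
We treat the grids separately. For $J$ in a fixed grid put
\[
u_J=\sum_{J(Q)=J}T_{j(Q)}b_Q^s,\qquad
a_J=\sum_{J(Q)=J}\frac{|Q|}{|J|},\qquad
D(J)=\sum_{I\supseteq J}a_I .
\]
By \eqref{bprops}, $|u_J|\lc2^{\eps s}a_J\mathbf 1_J$. The set
$E_s=\{\sum_Ja_J\mathbf 1_J>2^s\}$ has measure at most
$2^{-s}\|f\|_1$. For $0\le i\le4^s$ let
\[
w_i=\sum_{J:\,D(J)\le i2^{-s}}u_J .
\]

Let $x\notin E_s$. Each partial sum occurring in $B_s(x)$ has the form
$\sum_{J\supseteq J_0}u_J(x)$ with $x\in J_0$. Take
$i=\lceil2^sD(J_0)\rceil\le4^s$. All terms of this partial sum occur in
$w_i(x)$. The other terms of $w_i(x)$ come from cubes with
$x\in J\subsetneq J_0$ and $D(J)\le D(J_0)+2^{-s}$, and the sum of
$a_J$ over those cubes is at most $2^{-s}$. Therefore
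\[
\Big|\sum_{J\supseteq J_0}u_J(x)\Big|
\le C2^{(\eps-1)s}+\sum_Q|U_Q(x)|+V^*(x),
\]
where $V^*=\max_{i\le4^s}\big|\sum_{D(J(Q))\le i2^{-s}}V_Q\big|$.

Label $Q$ by the integer $\lceil2^sD(J(Q))\rceil$. An initial segment
of $\{1,\dots,4^s\}$ is a disjoint union of at most $2s+1$ dyadic
blocks, and each label belongs to $2s+1$ blocks. Applying Lemma
\ref{microlocal} to every block we get
\[
\|V^*\|_2^2\lc s^22^{-\gamma s/2}\|f\|_1 .
\]
Thus, outside a set of measure $O(2^{-s}\|f\|_1)$, the function $B_s$
is bounded by the sum of $C2^{(\eps-1)s}$, a function with $L^1$ norm
$O(2^{-s/2}\|f\|_1)$, and a function with $L^2$ norm
$O(s2^{-\gamma s/4}\|f\|_1^{1/2})$. It remains to sum in $s$ and use
Chebyshev's inequality. \qed

\section{Proof of Proposition \ref{planeprop}}\label{planesec}

Write $\Phi=\Phi_{1/2}$. After dividing the circle into four arcs and
rotating, we may assume that only the directions $\theta=(1,p)'$ with
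$|p|\le1$ occur. We use the slope $p$ as the angular variable, noting
that $dp\approx d\theta$, and extend all functions by zero to
$p\in\R$. Let $\chi\in C^\infty_0((1/8,4))$ be nonnegative and equal to
$1$ on $[1/4,2]$. For $H\ge0$ we then have $T_jH\lc K_jH$, where
\[
K_jH(x)=\iint H(x-2^jt(1,p),p)\,\chi(t)\,dt\,dp .
\]
For $p\in\R$ and $0<r\le1$ define the linear map
\begin{equation}\label{shear}
S_{p,r}z=(z_1,\,pz_1+rz_2).
\end{equation}
A {\it $(j,r)$-box} is a subset of $\R^2\times\R$ of the form
\[
\big(y_0+S_{p,r}[0,2^j]^2\big)\times[p-r,p+r].
\]
Its base has area $r4^j$.

We need a Littlewood--Paley inequality, an estimate for the heat flow,
and a lemma which combines the two. Quotients $0/0$ are read as $0$.

\begin{lemma}\label{carleson}
Let $u_i$, $\nu_i$ be finitely many integrable functions on $\R^2$,
with $\nu_i\ge0$. Suppose that $\sum_{i<j}\int_D\nu_i\le\Lambda|D|$ for
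all $j\in\Z$ and all axis-parallel squares $D$ of side $2^j$. Then,
with $w(\zeta)=\min\{|\zeta|,|\zeta|^{-1}\}^8$,
\[
\sum_j\int w(2^j\zeta)\Big|\sum_{i<j}\widehat u_i(\zeta)\Big|^2d\zeta
\lc\Lambda\sum_i\int\frac{|u_i|^2}{\nu_i} .
\]
\end{lemma}

\begin{proof}
Call the right side $\mathcal E$. Let
$\widehat\psi_i(\zeta)=(1+|2^i\zeta|^2)^{-2}$; the Bessel kernel
$\psi_0$ is bounded and decays exponentially. By hypothesis
$\sum_i\nu_i(y)\,dy\otimes\delta_{2^i}$ is a Carleson measure on
$\R^2\times(0,\infty)$ of norm $O(\Lambda)$. Carleson's embedding
theorem \cite[Ch.~II]{st} gives
\[
\sum_i\int\big(|\psi_i*h|^2+|\psi_i*\psi_i*h|^2\big)\nu_i
\lc\Lambda\|h\|_2^2 .
\]
Put $g_i=\psi_i*u_i$ and $v=\sum_i\psi_i*g_i$. By duality
$\|v\|_2^2\lc\mathcal E$ and
$\|g_i\|_2^2\lc\Lambda\int|u_i|^2/\nu_i$. Now
\[
\sum_{i<j}\widehat u_i=\widehat v
+\sum_{i<j}(\widehat\psi_i^{\,-1}-\widehat\psi_i)\widehat g_i
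-\sum_{i\ge j}\widehat\psi_i\widehat g_i .
\]
After multiplication by $w(2^j\zeta)^{1/2}$ the coefficient of
$\widehat g_i$ is $O(4^{-|i-j|})$, uniformly in $\zeta$. Since also
$\sum_jw(2^j\zeta)\lc1$, the left side in the lemma is
$\lc\|v\|_2^2+\sum_i\|g_i\|_2^2\lc\mathcal E$.
\end{proof}

Let $\Gamma_r$ denote convolution in $p$ with the centered Gaussian
density of variance $r^2$, and let $D_r=r\partial_p\Gamma_r$. The next
lemma is a variant of de Bruijn's identity for the entropy.

\begin{lemma}\label{heat}
Let $v\ge0$ be bounded and supported in $[-1,1]$. For every $k\ge0$,
\[
\int_0^1\!\int\frac{|D_rv|^2}{\Gamma_r[\Phi(v)]}\,dp\,\frac{dr}r
\lc\int\Phi(v)\,dp+\log(2+k)\int v\,dp+(1+k)^{-2}.
\]
\end{lemma}

\begin{proof}
Let $\Psi(t)=\int_0^t\int_1^u\Phi(\tau)^{-1}d\tau\,du$. Then
$\Psi''=1/\Phi$. Moreover $\Psi\le C\Phi$, since
$\int_1^u\Phi^{-1}\lc\log^{1/2}(e+u)$; this is where the exponent $1/2$
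enters. From $\Phi(\tau)\ge\tau$ we get, for $0<\delta\le1$,
\begin{equation}\label{psilow}
-\Psi(t)\le\int_0^t\log^+(1/u)\,du\le t\log(1/\delta)+\delta .
\end{equation}
Assume $v\ne0$ and put $v_r=\Gamma_rv$. Then
$\partial_rv_r=r\partial_p^2v_r$, and
$\Gamma_r[\Phi(v)]\ge\Phi(v_r)$ by Jensen's inequality. An integration
by parts, justified by the Gaussian decay of $v_r$, gives for $r_0>0$
\[
\int_{r_0}^1\!\int\frac{|D_rv|^2}{\Phi(v_r)}\,dp\,\frac{dr}r
=\int\Psi(v_{r_0})\,dp-\int\Psi(v_1)\,dp .
\]
The first term is at most $C\int\Phi(v_{r_0})\le C\int\Phi(v)$. For the
second use \eqref{psilow} with $\delta=(1+k)^{-2}e^{-|p|}$, and
$\int|p|v_1\,dp\lc\int v\,dp$.
\end{proof}

\begin{lemma}\label{stopped}
Let $h\ge0$ be bounded and integrable, and let $L:\R^2\to\Z$ be
measurable. For $i\in\Z$ let $\Omega_i(y,p)\ge0$ be bounded, and zero
unless $|p|\le1$ and $i\ge L(y)$. Assume that
\begin{equation}\label{boxcond}
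\sum_{i<j}\iint_Bh\,\Phi(\Omega_i)\,dp\,dy\lc r4^j
\quad\text{for every $(j,r)$-box $B$.}
\end{equation}
Put $H_j=h\sum_{i<j}\Omega_i$. Then $\meas\{\sup_jK_jH_j>1\}$ is
bounded by a constant times
\begin{equation}\label{rhs}
\int h(y)\Big(1+\sum_{i\ge L(y)}\int
\big[\Phi(\Omega_i)+\Omega_i\log(2+i-L(y))\big]\,dp\Big)\,dy .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that only finitely many $\Omega_i$ are nonzero. Let
$\phi$ be as in \S\ref{badsec}. If the multiplier $\phi(2^j\xi_2)$ is
applied to $K_jH_j$, the result is dominated by the Hardy--Littlewood
maximal function of $h\sum_i\int\Omega_i\,dp$. It therefore suffices
to show that
\begin{equation}\label{highfreq}
\sum_j\int_{2^j|\xi_2|\ge2}|\widehat{K_jH_j}|^2\,d\xi
\lc\int_0^1I(r)\,\frac{dr}r
\end{equation}
is bounded by \eqref{rhs}, where
\[
I(r)=\sum_j\int_{1\le r2^j|\xi_2|\le2}|\widehat{K_jH_j}(\xi)|^2\,d\xi .
\]

As an operator in $p$, $D_r$ has the multiplier $a(r\eta)$, with
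$a(u)=iue^{-u^2/2}$. Consequently
\[
\widehat{K_jH_j}(\xi)=\int\Big[\int
\frac{\chi(t)\,e^{-i2^jt(\xi_1+p\xi_2)}}{a(r2^jt\xi_2)}\,dt\Big]
\widehat{D_rH_j}(\xi,p)\,dp .
\]
For $1\le r2^j|\xi_2|\le2$ the bracket is
$O((1+2^j|\xi_1+p\xi_2|)^{-8})$. This bound has integral $O(r)$ in
$p$. It is also $\lc w(2^j\zeta)$, where
$\zeta=S_{p,r}^{T}\xi=(\xi_1+p\xi_2,r\xi_2)$. By the Cauchy--Schwarz
inequality,
\[
I(r)\lc r\int\sum_j\int w(2^jS_{p,r}^T\xi)\,
|\widehat{D_rH_j}(\xi,p)|^2\,d\xi\,dp .
\]

Fix $p$ and $r$, and set
\[
u_i(z)=(hD_r\Omega_i)(S_{p,r}z,p),\qquad
\nu_i(z)=(h\Gamma_r[\Phi(\Omega_i)])(S_{p,r}z,p).
\]
Let $D$ be a square of side $2^j$ and $n\in\Z$. The set
$S_{p,r}D\times[p+(2n-1)r,\,p+(2n+1)r]$ is covered by $2|n|+1$
$(j,r)$-boxes. On this interval of slopes the Gaussian centered at $p$
is $O(r^{-1}e^{-n^2/2})$. Hence \eqref{boxcond} implies the hypothesis
of Lemma \ref{carleson} with $\Lambda\lc1/r$. Changing variables back
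we obtain
\[
I(r)\lc\sum_i\iint h(y)\,
\frac{|D_r\Omega_i|^2}{\Gamma_r[\Phi(\Omega_i)]}\,dp\,dy .
\]
Insert this in \eqref{highfreq} and apply Lemma \ref{heat} to
$v=\Omega_i(y,\cdot)$, with $k=i-L(y)$. Since
$\sum_k(1+k)^{-2}<\infty$, the result is bounded by \eqref{rhs}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{planeprop}, conclusion]
Consider first $G=g\widetilde\Omega$. Fix $i_0\in\Z$ and apply Lemma
\ref{stopped} with $h=g$, $L\equiv i_0$,
$\Omega_{i_0}=\widetilde\Omega$ and all other $\Omega_i$ zero.
Condition \eqref{boxcond} holds because
$g\int\Phi(\widetilde\Omega)\,dp\lc1$. Thus
$\meas\{\sup_{j>i_0}K_jG>1\}\lc\|f\|_1$, and we let $i_0\to-\infty$.

For the remainders let $W=f\Phi(\Omega)$. We select boxes in stages,
in decreasing order of $j$. At stage $j$, as long as there is a
$(j,r)$-box, for some $r$, whose part outside all previously selected
boxes has $W$-integral larger than $r4^j$, we select one. For such a
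box necessarily $2r\|W\|_\infty>1$ and $r4^j<\|W\|_1$. So nothing is
selected for large $j$, and every stage ends after finitely many steps.

Let $\kappa(y,p)$ be the stage at which $(y,p)$ is first covered, with
$\kappa=-\infty$ if this never happens. By construction
\begin{equation}\label{left}
\iint_BW\mathbf 1_{\{\kappa<j\}}\le r4^j
\quad\text{for every $(j,r)$-box $B$.}
\end{equation}
For a selected $(j,r)$-box $B$, the points $y+t(1,p)$ with $(y,p)\in B$
and $0\le t\le2^{j+2}$ lie in a parallelogram of area $O(r4^j)$. The
union $E$ of these parallelograms satisfies
$\meas(E)\lc\|W\|_1\lc\|f\|_1$. Outside $E$ we have
$K_jH=K_j(H\mathbf 1_{\{\kappa<j\}})$ for all $j$ and all $H$.

Put $L(y)=L(Q)$ for $y\in Q\in\fQ$, and $L(y)=0$ elsewhere. Let
$\Omega_i$ be the restriction of $\Omega$ to the set where
\[
y\in\textstyle\bigcup Q,\qquad\max\{\kappa(y,p),L(y)\}=i,\qquad
\Omega(y,p)>2^{\eps(i-L(y))}.
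\]
These sets are disjoint, and on the $i$-th one
$\log(2+i-L(y))\lc\log^{1/2}(e+\Omega)$. With $h=f$, the expression
\eqref{rhs} is therefore $O(\|f\|_1)$, and \eqref{boxcond} follows from
\eqref{left}.

Finally, the function $\sum_s\sum_{L(Q)=j-s}R_Q^s$ is the restriction
of $F$ to the set where $y\in\bigcup Q$, $L(y)<j$ and
$\Omega>2^{\eps(j-L(y))}$. Its product with
$\mathbf 1_{\{\kappa<j\}}$ is at most $f\sum_{i<j}\Omega_i$. Lemma
\ref{stopped} now gives the required estimate outside $E$.
\end{proof}

\section{Proof of Proposition \ref{lowerprop}}\label{lowersec}

We continue to use slopes. For $H\ge0$ supported in
$[0,1]^2\times[0,1]$ let
\[
\cN H(x)=\sup_{r>0}\frac1r\int_0^r\!\int H(x-t(1,p),p)\,dp\,dt .
\]
If $\Omega(y,(1,p)')=H(y,p)$, a dyadic decomposition in $t$ shows that
$\cN H\lc M_\Omega\mathbf 1_{[0,1]^2}$.

\subsection*{A single scale}
We use a familiar form of the Besicovitch construction (see
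\cite{ke}) together with C\'ordoba's $L^2$ argument \cite{co}. For
$\sigma\in\{0,1\}^k$ let
\[
q_\sigma=\sum_{i=1}^k\sigma_i2^{-i},\qquad
\ell_\sigma(t)=\sum_{i=1}^k\sigma_i2^{-i}(t-t_i),\qquad t_i=3-\frac ik .
\]
Inside the cell $P=[0,3]\times[-4,4]$ consider the strips
\begin{align*}
U_\sigma&=\{0\le z_1\le1,\ |z_2-\ell_\sigma(z_1)|<2^{-k-1}\},\\
Z_\sigma&=\{2\le z_1\le3,\ |z_2-\ell_\sigma(z_1)|<2^{-k-2}\}.
\end{align*}
The $U_\sigma$ are disjoint. Indeed, let $i$ be the first index at
which $\sigma$ and $\sigma'$ differ. Since the $t_l$ decrease,
$|\ell_\sigma(t)-\ell_{\sigma'}(t)|\ge(t_i-t)2^{-k}\ge2^{-k}$ for
$t\le1$. We may therefore partition $P$ into $2^k$ sets
$P_\sigma\supset U_\sigma$ of equal area, each a finite union of
polygons.

The $Z_\sigma$ overlap heavily. If $t_i\le t\le t_i+1/k$, then
$\sum_{l\ge i}2^{-l}|t-t_l|\le2^{2-i}/k$. Fixing the first $i-1$
digits of $\sigma$ in all possible ways, we see that the section of
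$\bigcup Z_\sigma$ at $z_1=t$ has length $O(k^{-1}+2^{i-k})$. Thus
$n=\sum\mathbf 1_{Z_\sigma}$ is supported in a set of area $O(1/k)$.
Moreover $\int n=1/2$, and $\int n^2\lc k$ since
\[
|Z_\sigma\cap Z_{\sigma'}|\lc
\frac{4^{-k}}{2^{-k}+|q_\sigma-q_{\sigma'}|}.
\]
For a small constant $c_1$ the set $Z=\{n>c_1k\}$ carries at least
half of $\int n$. By the Cauchy--Schwarz inequality,
$|Z|\ge c_2|P|/k$.

Let $H^*(z,q)=2^k\mathbf 1_{[q_\sigma,q_\sigma+2^{-k}]}(q)$ for
$z\in P_\sigma$, and $H^*=0$ for $z\notin P$. If $x\in Z_\sigma$,
$0\le x_1-t\le1$ and $0\le q-q_\sigma\le2^{-k}/12$, then
$x-t(1,q)\in U_\sigma$. Hence
\begin{equation}\label{gadget}
\frac13\int_0^3\!\int H^*(x-t(1,q),q)\,dq\,dt\ge\frac{n(x)}{36}
>\frac{c_1k}{36},\qquad x\in Z .
\end{equation}

\subsection*{Iteration}
We construct functions $H_0,\dots,H_k$ of the form
\[
H_m(y,p)=\sum_J\mathbf 1_{V_J}(y)\,|J|^{-1}\mathbf 1_J(p).
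\]
Here $J=[p_J,p_J+2^{-km}]$ runs through the dyadic subintervals of
$[0,1]$ of length $2^{-km}$, and the $V_J$ are finite unions of
polygons which partition $[0,1]^2$ up to a null set. This determines
$H_0$. Let
\[
E_m=\{x\in[0,1]^2:\cN H_m(x)>c_1k/36\}.
\]

Suppose $H_m$ is given. Extend $P_\sigma$ and $Z$ periodically, with
period cell $P$, to sets $\widetilde P_\sigma$ and $\widetilde Z$. For
small $\rho>0$ define $H^\rho$ by assigning to the points of
\[
V_J\cap\rho S_{p_J,|J|}\widetilde P_\sigma
\]
the subinterval $p_J+|J|[q_\sigma,q_\sigma+2^{-k}]$ of $J$; see
\eqref{shear}. Then $H^\rho$ has the form required of $H_{m+1}$.

As $\rho\to0$, the indicator of $\rho S_{p_J,|J|}\widetilde P_\sigma$
tends to $2^{-k}$ weak-$*$ in $L^\infty$. For fixed $x$ and $r$, the
average in the definition of $\cN H^\rho(x)$ is a finite sum of
integrals of these indicators against fixed $L^1$ functions of $y$. It
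therefore converges to the corresponding average of $H_m$. In
particular, every $x\in E_m$ satisfies $\cN H^\rho(x)>c_1k/36$ for all
small $\rho$.

The same inequality holds at each point of
$\rho S_{p_J,|J|}\widetilde Z$ whose period cell is contained in
$V_J$. This is \eqref{gadget} after an affine change of variables. The
cells which meet the boundary of $V_J$ have total area $o(1)$, and the
indicator of $\rho S_{p_J,|J|}\widetilde Z$ tends weak-$*$ to
$|Z|/|P|$. Consequently
\[
\liminf_{\rho\to0}\,\meas\{x\in[0,1]^2:\cN H^\rho(x)>c_1k/36\}
\ge|E_m|+\frac{c_2}k(1-|E_m|).
\]
Taking $H_{m+1}=H^\rho$ with $\rho$ small enough at each step, we
arrive at $|E_k|\ge(1-e^{-c_2})/2$. Define
$\Omega^k(y,(1,p)')=H_k(y,p)$, and $\Omega^k=0$ for all other
directions. This function has the stated properties. \qed

\section{Open problems}\label{open}

\subsection{\it Even kernels}
Can $\|\Omega_e\|_{(2)}$ be replaced by $\|\Omega_e\|_{(1)}$ in Theorem
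\ref{mainthm}? The second logarithm is used only for the good
function, in Proposition \ref{goodprop}(iii).

\subsection{\it Odd kernels in the plane}
The proof of Theorem \ref{planethm} relies on positivity. We do not
know whether $\|\Omega\|_{(1/2)}<\infty$ implies a weak type $(1,1)$
bound for $T^*_\Omega$ when $d=2$ and $\Omega$ is odd.

\subsection{\it Higher dimensions}
For $d\ge3$, what is the least $\alpha$ such that $M_\Omega$ is of weak
type $(1,1)$ whenever $\|\Omega\|_{(\alpha)}<\infty$?

\end{document}
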